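\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divr}{div}

\title{Dodecagonal quasicrystals as exact ground states of the Lifshitz--Petrich energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
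We study global minimizers of the Lifshitz--Petrich energy, the standard Landau model of quasicrystals, in the whole plane. For every sufficiently large finite stiffness we show that the uniform state loses minimality in a discontinuous transition. In an explicit parameter interval beyond the transition point, the ground state is an analytic quasiperiodic function with twelve-fold symmetry, and no periodic function attains the minimal energy. No ansatz is imposed on the competitors. The proof combines a sharp inequality for the cubic resonance of the critical modes with a Newton scheme and a localization of the energy.
\end{abstract}

\tableofcontents

\section{Introduction}
Quasicrystals with twelve-fold symmetry are observed in alloys, on vibrated liquid surfaces and in soft matter. A common explanation, rooted in Landau theory \cite{AM,MT}, is that the system favours two wavelengths and that cubic interactions lock waves of these lengths to each other. The standard model of this mechanism is due to Lifshitz and Petrich \cite{LP}. The evidence that it has quasicrystalline ground states consists of simulations and of comparisons between selected candidates. To our knowledge no proof was known, even in the limit of infinite stiffness.

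In this paper we give a proof at finite stiffness. We minimize the energy per unit area
\begin{equation}\label{eq:energy}
\F(u):=\liminf_{\ell\to\infty}\fint_{B_\ell}e(u),\qquad e(u):=\frac1{2\eps^2}(Au)^2+W(u),
\end{equation}
where
\[
A:=(1+\Delta)(q^2+\Delta),\qquad q:=2\cos\frac\pi{12},\qquad W(u):=-\frac\mu2u^2-\frac13u^3+\frac14u^4 .
\]
A function $u:\R^2\to\R$ is \emph{admissible} if $\sup_x\|u\|_{H^4(B_1(x))}<\infty$, and minimizers are always taken among all admissible functions. The parameter $\eps^{-2}$ is the \emph{stiffness}. The symbol $A(k)=(1-|k|^2)(q^2-|k|^2)$ vanishes on the union $\Gamma$ of two circles, which carry the \emph{critical modes}. The uniform state $u=0$ is linearly stable for $\mu<0$.

Our starting point is the resonance argument of Shalova and Schlichting \cite[Section~5.3]{SS} for the McKean--Vlasov free energy on a sphere. They diagonalize the interaction and collect the critical modes, which may come from several eigenspaces of the Laplacian. A combination $v$ of these modes with $\int v^3\ne0$ then forces a discontinuous transition before the point of linear stability. This argument produces a competitor, but does not identify the new minimizer. For \eqref{eq:energy} we find the best resonant combination and show that it determines the ground state.

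In Section~\ref{sec:structure} we prove the sharp resonance inequalities. In Section~\ref{sec:bif} we continue the optimal combination to an exact quasiperiodic critical point. In Section~\ref{sec:pt} we compare this critical point with an arbitrary function, first on large balls and then in the plane. Throughout, $c$ and $C$ are positive constants independent of $\eps$, $\mu$ and $u$.

\subsection{Main results}
Identify $\R^2$ with $\mathbb C$ and set
\[
\zeta:=e^{i\pi/6},\qquad M:=\Z[\zeta],\qquad \Sigma:=\{\zeta^j,\ \zeta^j(1+\zeta):0\le j<12\}\subset\Gamma .
\]
The group $M$ has rank four and is dense in the plane. Let $\T:=\operatorname{Hom}(M,\R/2\pi\Z)$ be its dual four-torus. We write $m(\theta)$ for the pairing of $m\in M$ with a point of $\T$ or of its tangent space $\R^4$. Put
\[
\mu_*:=-\frac{128}{1269}\approx-0.1009,\qquad a:=\frac{4+\sqrt{16+141\mu}}{141}.
\]

\begin{theorem}[Quasicrystalline ground states]\label{th:main}
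There is $\eps_0>0$ such that for every $\eps\in(0,\eps_0)$ there is a transition point $\mu_c=\mu_*+O(\eps^2)$ with the following properties.
\begin{enumerate}
\item For $\mu<\mu_c$ the uniform state is a minimizer of $\F$, and it is the only almost periodic one.
\item For $\mu_c\le\mu\le-9/100$ there is a real-analytic minimizer
\[
u_*(x)=\sum_{m\in M}\hat U(m)e^{i\kappa m\cdot x},
\]
invariant under rotation by $\pi/6$, with
\[
\kappa=1+O(\eps^3),\qquad\sum_{m\in M}|\hat U(m)-a1_\Sigma(m)|=O(\eps^2).
\]
\item In this range the almost periodic minimizers are exactly the rotations of the functions $\sum_m\hat U(m)e^{im(\theta)}e^{i\kappa m\cdot x}$ with $\theta\in\T$, together with $0$ if $\mu=\mu_c$.
\end{enumerate}
In particular, for $\mu_c<\mu\le-9/100$ no periodic function is a minimizer.
\end{theorem}

Almost periodicity, in the sense of Bohr, enters only in the uniqueness statements. Some such condition is needed because $\F$ does not see local defects. Theorem~\ref{th:stability} gives a quantitative statement for all admissible functions. The endpoint $-9/100$ comes from our estimates and is not claimed to be optimal.

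\subsection{Literature review}
\paragraph{Two-scale models.}
Lifshitz and Petrich \cite{LP} compared stripes, hexagons and the $24$-wave dodecagonal state at infinite stiffness. Further candidates, and finite stiffness, are studied in \cite{JTZS,SBL}. The number $\mu_*$ is the transition point that the $24$-wave ansatz predicts.

\paragraph{Quasipatterns.}
For the Swift--Hohenberg equation, approximate quasiperiodic solutions were constructed in \cite{IR}, and exact ones in \cite{BIS} by a Nash--Moser method. These results concern existence and not minimality. Our construction uses the positivity of the second variation, and so excludes no parameter values. It adapts the substitution used in KAM theory by Moser \cite{Mos} and by Salamon and Zehnder \cite{SZ}. The link between twelve-fold symmetry and the root lattice $D_4$ is classical \cite{BJS}.

\paragraph{Ground states.}
The crystallization problem is reviewed in \cite{BL}. Periodic ground states of isotropic energies are known for certain pair potentials \cite{Th}, for planar point charges \cite{MS}, and for sharp-interface models of lamellae \cite{DR,Reg}. Aperiodic ground states are known for lattice models that encode tilings \cite{Rad}. As in \cite{Th,MS}, we obtain a global bound by summing local ones. Our analysis on large balls uses ideas from trilinear compensated compactness \cite{JMR} and from profile decompositions \cite{Ger}.

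\section{The structure of the critical modes}\label{sec:structure}

\subsection{Resonant triangles}
For $m\in M$ write $|m|^2=r+s\sqrt3$ with integers $r,s$, and put $Q(m):=r-s$ and $N(m):=r^2-3s^2$. The image $m^\star$ of $m$ under $\zeta\mapsto\zeta^5$ satisfies $|m^\star|^2=r-s\sqrt3$. Hence $Q$ is a positive combination of $|m|^2$ and $|m^\star|^2$, and $\|m\|:=Q(m)^{1/2}$ is a Euclidean norm on $M\otimes\R$. Since $N(m)=|m|^2|m^\star|^2$ is an integer,
\begin{equation}\label{eq:dioph}
|m|\ge c\|m\|^{-1}\qquad\text{for }m\ne0 .
\end{equation}

\begin{lemma}[Geometry of resonances]\label{lem:geom}
\leavevmode
\begin{enumerate}
\item[(a)] $M\cap\Gamma=\Sigma$, and $(M,2Q)$ is the root lattice $D_4$, with set of roots $\Sigma$.
\item[(b)] If $k\in\Sigma$ and $l,\,k-l\in\Gamma$, then $l\in\Sigma$.
\item[(c)] Every coset of $M$ in $\mathbb C$ other than $M$ contains at most two points of $\Gamma$.
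\end{enumerate}
\end{lemma}
\begin{proof}
(a) Since $q^2=2+\sqrt3$, we have $Q=1$ on $M\cap\Gamma$. The vectors with $Q=1$ form a simply laced root system of rank at most four with at least $24$ roots. The only such system is $D_4$, which has exactly $24$.

(b) A root of $D_4$ is an ordered sum of two roots in eight ways, and $\Gamma\cap(k-\Gamma)$ has at most eight points.

(c) Suppose that a coset other than $M$ contains three points of $\Gamma$.

If they are collinear, two lie on one circle and the third on the other. Let $m,m'$ join the third point to the first two. By the power of a point, $|m||m'|=q^2-1$, so $N(m)N(m')=4$. Since $N\not\equiv2\pmod3$, we may assume $N(m)=1$. Then $|m|^2$ is a positive unit of $\Z[\sqrt3]$, so $|m|$ is an integer power of $q$. As $q-1\le|m|\le q+1$, we get $m\in\Sigma$. Now (b) puts the points in $M$, a contradiction.

Otherwise write the points as $k,k-m_1,k-m_2$. The relations $k\bar m_i+\bar km_i\in M$ show that $k\in\mathbb Q(\zeta)$. Let $k',k''$ be two of the points that lie on the same circle. They have the same negative valuations, because $k'-k''\in M$. Since $|k'|^2=|k''|^2$ is a unit, the valuations of each at $\mathfrak p$ and at $\bar{\mathfrak p}$ are opposite. So all their valuations agree, and $k''/k'$ is an element of $M$ of modulus one, that is, a twelfth root of unity. Choose a prime $\mathfrak p$ at which $k'$ has negative valuation. Then $k''/k'\equiv1$ modulo $\mathfrak p$. Also $\mathfrak p\ne\bar{\mathfrak p}$, so $\mathfrak p\nmid6$, because $M$ has only one prime above each of $2$ and $3$. Twelfth roots of unity are distinct modulo such a prime. Thus $k'=k''$, a contradiction.
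\end{proof}

The directions of the roots are the $24$ multiples of $\pi/12$. Thus two roots are parallel in the plane only if they are equal or opposite. In particular, the circles in (b) meet transversally.

\subsection{Resonance inequalities}
\begin{definition}[Amplitudes]
An \emph{amplitude} is a vector $z\in\mathbb C^\Sigma$ with $z_{-k}=\bar z_k$. Let $p,T,K$ be the second, third and fourth moments of $\sum_kz_ke^{ik(\theta)}$ on $\T$. With $\psi_m:=\sum_{k+l=m}z_kz_l$,
\[
p=\psi_0,\qquad T=\sum_{k\in\Sigma}\psi_k\bar z_k,\qquad K=\sum_{m\in M}|\psi_m|^2 .
\]
We set $H(z):=-\frac\mu2p-\frac13T+\frac14K$ and $\tau:=T/p$, with $\tau=0$ for $z=0$.
\end{definition}

In this subsection we use coordinates in which the roots are $\pm e_i\pm e_j$. The twelve \emph{lines} $\{\pm k\}$ form three orthogonal \emph{frames}, such as $\{e_1\pm e_2,e_3\pm e_4\}$. Lines in different frames are not orthogonal. Give the line $\{\pm k\}$ the mass $2|z_k|^2$. Let $\frac12+\sigma$ be the largest fraction of the mass carried by an image of the six lines $e_1\pm e_j$ under an automorphism of $D_4$. Averaging over the four coordinates shows that $0\le\sigma\le\frac12$. For $z=0$ put $\sigma=0$.

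\begin{lemma}\label{lem:moments}
Every amplitude satisfies
\begin{equation}\label{eq:moments}
K\ge\tfrac{11}8p^2+\tfrac{27}{16}p\tau^2,\qquad
\tau^2\le\tfrac83(1-3\sigma^2)p,\qquad
|\psi_m|\le\tfrac12\bigl(\tfrac12+\sigma\bigr)p\ \text{ if }Q(m)\ge2 .
\end{equation}
On a sphere $p=\mathrm{const}>0$, the maximizers of $T$ are $z_k=\sqrt{p/24}\,e^{ik(\theta)}$ with $\theta\in\T$. The maximum is nondegenerate in the directions normal to this torus.
\end{lemma}
\begin{proof}
\textbf{Fourth moment.} Sum the products of the masses over ordered pairs of lines. Let $S_0,S_1,S_2$ be the contributions of equal lines, of lines in different frames, and of distinct lines in one frame. Let $K_i$ be the part of $K$ with $Q(m)=i$. If four roots add up to zero and no two are opposite, then the numbers $Q(k_1+k_j)$, $j=2,3,4$, are positive integers with sum $4$. So they are $1,1,2$ in some order. Consequently there is a real number $n$ with
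\[
K_0=p^2,\quad K_1=S_1+2n,\quad K_2=2S_2+n,\quad K_3=S_1,\quad K_4=\tfrac12S_0 .
\]
A vector with $Q=2$ is the sum of exactly three unordered pairs of roots. Cauchy--Schwarz gives $K_2\le6S_2$, that is, $n\le4S_2$. Therefore
\[
K-\tfrac{27}{16}K_1\ge p^2+\tfrac5{16}S_1+\tfrac12(S_0+S_2)=\tfrac{21}{16}p^2+\tfrac3{16}(S_0+S_2).
\]
Here $S_0+S_2$ is the sum of the squared masses of the three frames, hence at least $p^2/3$. As $K_1\ge p\tau^2$, the first inequality follows.

\textbf{Third moment.} Choose coordinates in which the lines $e_1\pm e_j$ carry the fraction $t=\frac12+\sigma$. In frame $i$, let $y_i^2$ be the mass of the two lines that involve $e_1$, and $x_i^2$ the mass of the other two. There are $16$ triples of lines that form triangles, and each contributes twelve terms to $T$. They fall into four blocks of four, according to the half-frames that they use. Cauchy--Schwarz in each block, followed by the AM--GM and Cauchy--Schwarz inequalities, gives
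\[
|T|\le6(x_1x_2x_3+x_1y_2y_3+y_1x_2y_3+y_1y_2x_3)\le6\sqrt{\frac{1-t}3}\Bigl(\frac{1-t}3+t\Bigr)p^{3/2}.
\]
The square of the right-hand side is $\frac83(1-3\sigma^2-2\sigma^3)p^3$.

If $T=\sqrt{8/3}\,p^{3/2}$, equality in these steps forces all $|z_k|$ to be equal, and the phases to add up to zero on every triangle. By induction on the height of a root, the phases are then the values of a homomorphism on $M$.

At $z\equiv b>0$ write $z_k=(b+\dot x_k)e^{i\varphi_k}$. The second variation of $T$ on the sphere is a positive multiple of
\[
\dot x\cdot(\mathsf A-4)\dot x-b^2\sum_{\text{triangles}}(\varphi_k+\varphi_l+\varphi_n)^2,\qquad\textstyle\sum\dot x=0 .
\]
Here $\mathsf A$ is the adjacency matrix of the complete tripartite graph on the lines, and it is nonpositive on vectors with sum zero. By the same induction, the kernel consists of $\dot x=0$, $\varphi_k=k(\xi)$ with $\xi\in\R^4$.

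\textbf{Coefficients.} The vectors with $Q=2$ are all equivalent to $2e_1$. A sum of two roots with $Q\ge3$ comes from a single pair, whose members agree in a nonzero coordinate. So after an automorphism all roots that occur in $\psi_m$ have first coordinate $1$. Then $|\psi_m|$ is at most the sum of $|z_k|^2$ over such roots.
\end{proof}

Note that $141a^2-8a=\mu$. By symmetry, $\mathcal Z:=\{(ae^{ik(\theta)})_k:\theta\in\T\}$ is a torus of critical points of $H$, with value $H_*:=32a^3-846a^4$. This value is strictly decreasing in $\mu$ and vanishes at $\mu_*$.

\begin{lemma}[One family of modes]\label{lem:one}
For $\mu_*\le\mu\le-9/100$ we have $H\ge H_*+\frac58\sigma^2p^2$. The minimizers of $H$ are the points of $\mathcal Z$, together with $0$ if $\mu=\mu_*$. On $\mathcal Z$ the Hessian $D^2H$ is nonnegative, and its kernel is the tangent space of $\mathcal Z$.
\end{lemma}
\begin{proof}
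Here $\frac{16}{423}\le a\le\frac1{24}$, so $\gamma:=\frac{47}{32}-\frac1{18a}$ satisfies $\gamma\ge0$ and $\frac{11}{32}-\gamma\ge\frac5{24}$. By \eqref{eq:moments},
\begin{align}
H&\ge p\Bigl[-\frac\mu2-\frac\tau3+\frac{27}{64}\tau^2+\frac{11}{32}p\Bigr]\label{eq:Hlow}\\
&=H_*+\gamma(p-24a^2)^2+p\Bigl[\Bigl(\frac{11}{32}-\gamma\Bigr)\Bigl(p-\frac38\tau^2\Bigr)+\frac{(\tau-8a)^2}{48a}\Bigr].\notag
\end{align}
Since $p-\frac38\tau^2\ge3\sigma^2p$, all claims follow from Lemma~\ref{lem:moments}.
\end{proof}

Fix an interval $\I=[\mu_*-\delta_0,-9/100]$, $\delta_0>0$, on which the statement about the Hessian remains true. From now on $\mu\in\I$. We have $\min H=H_0:=\min(0,H_*)$. The next result will exclude superpositions of differently rotated copies of $\Sigma$.

\begin{proposition}[Several families of modes]\label{prop:several}
Let $z^1,z^2,\dots$ be amplitudes with $\sum_jp_j\le\bar p<\infty$. Then
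\begin{equation}\label{eq:several}
-\frac\mu2\bar p-\frac13\sum_jT_j+\frac14\sum_j\Bigl[K_j+\bigl(\tfrac12-\sigma_j\bigr)p_j(\bar p-p_j)\Bigr]\ge H_0 .
\end{equation}
Equality holds only if some $z^j$ minimizes $H$ and has $p_j=\bar p$.
\end{proposition}
\begin{proof}
By monotonicity in $\mu$ we may assume $\mu\ge\mu_*$. Order the amplitudes so that $p_1\ge p_2\ge\dots$. The left-hand side equals
\[
\frac{|\mu|}2\Bigl(\bar p-\sum_jp_j\Bigr)+\sum_j\Bigl[H(z^j)+\tfrac14\bigl(\tfrac12-\sigma_j\bigr)p_j(\bar p-p_j)\Bigr].
\]
By Lemma~\ref{lem:one} the term $j=1$ is at least $H_*+p_2^2(\frac58\sigma_1^2-\frac14\sigma_1+\frac18)\ge H_*+\frac1{10}p_2^2$. Move $\frac1{10}p_2^2$ to the term $j=2$. We have $\bar p-p_2\ge p_2$, and $\bar p-p_j\ge2p_j$ for $j\ge3$. By \eqref{eq:Hlow}, each term with $j\ge2$ is now at least
\[
p_j\Bigl[-\frac\mu2-\frac{\tau_j}3+\frac{27}{64}\tau_j^2+\frac{b_j}4p_j\Bigr],\qquad b_2=\frac{91}{40}-\sigma_2,\quad b_j=\frac{19}8-2\sigma_j\ \ (j\ge3).
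\]
In both cases $b_j\ge\frac{11}5(1-3\sigma_j^2)$, so $\frac14b_jp_j\ge\frac{33}{160}\tau_j^2$. The bracket is therefore at least $\frac9{200}-\frac13\tau_j+\frac58\tau_j^2\ge\frac1{1800}$. This gives the inequality and the equality case.
\end{proof}

\section{Plane: Bifurcation analysis}\label{sec:bif}

\subsection{Background}
Define $\iota:\R^2\to\T$ by $m(\iota x)=m\cdot x$. We look for critical points of the form $U(\iota(\kappa x))$, where $U=\sum_m\hat U(m)e^{im(\theta)}$ is a function on $\T$. On such functions $\nabla$, $\Delta$ and $A$ act through the frequency $\kappa m$. We write $\partial$ for the full gradient in $\theta$, and $\langle\cdot\rangle$ for the mean over $\T$. The Euler--Lagrange equation is
\[
F(U):=\eps^{-2}A^2U+W'(U)=0 .
\]
We call $U$ \emph{symmetric} if it is real and $\hat U$ is invariant under the dihedral group generated by $m\mapsto\zeta m$ and $m\mapsto\bar m$. Symmetric functions are even. We use the Banach algebra norms
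\[
\|U\|_r:=\sum_m|\hat U(m)|(1+\|m\|)^{30}e^{r\|m\|},
\]
and we put $U^0:=a\sum_{k\in\Sigma}e^{ik(\theta)}$. Since $z\equiv a$ is critical for $H$, the function $W'(U^0)$ has no frequencies in $\Sigma$.

\subsection{Main result}
\begin{theorem}[Stress-free quasicrystals]\label{th:exist}
For small $\eps$ and all $\mu\in\I$ there are $\kappa$ with $|\kappa-1|\le\eps^3$ and a symmetric real-analytic $U$ such that $F(U)=0$, $\|U-U^0\|_0\le C\eps^2$ and
\begin{equation}\label{eq:stress}
\sum_m|\hat U(m)|^2\,m(\xi)\,(A\nabla_kA)(\kappa m)=0\qquad\text{for all }\xi\in\R^4 .
\end{equation}
\end{theorem}

The proof uses the following lemma, which is proved in Appendix~\ref{app:A}.

\begin{lemma}[Newton step]\label{lem:newton}
There is an absolute constant $n_0$ with the following property. Fix $C_0$ and let $\eps$ be small. Suppose that $|\kappa-1|\le\eps^3$ and $0<\delta<r\le\eps^3$, and that $U$ is symmetric with $\|U-U^0\|_r\le C_0\eps^2$ and $\|F(U)\|_r\le1$. Then there is a symmetric $w$, depending continuously on $(U,\kappa)$, with
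\[
\|w\|_{r-\delta}\le C\delta^{-n_0}\|F(U)\|_r,\qquad\|F(U+w)\|_{r-\delta}\le C\delta^{-n_0}\|F(U)\|_r^2 ,
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
\textbf{Formal solution.} Put $\kappa=1+\eps^3t$ with $|t|\le1$, and seek a formal series $\sum_j\eps^jU^j$ of symmetric trigonometric polynomials. For $m\notin\Sigma$ the equation reads $A(\kappa m)^2\hat U(m)=-\eps^2\widehat{W'(U)}(m)$, and $A(m)\ne0$. This determines $\hat U^j(m)$ from lower orders. On $\Sigma$ we have $\eps^{-2}A(\kappa k)^2=O(\eps^4)$. So the remaining coefficients of $U^j$ solve a linear system whose matrix is $D^2H$ restricted to symmetric amplitudes. These amplitudes are real and the kernel of $D^2H$ is imaginary, so the matrix is invertible. We find $U^1=0$. Truncation gives, for any $n_1$, a function $U_0=U^0+O(\eps^2)$, continuous in $t$, with $\|F(U_0)\|_1\le\eps^{n_1}$ for small $\eps$.

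\textbf{Iteration.} Apply Lemma~\ref{lem:newton} repeatedly, starting from $U_0$ and $r=\eps^3$, with $\delta_j=2^{-j-2}\eps^3$. The residuals satisfy $f_{j+1}\le C\delta_j^{-n_0}f_j^2$. If $n_1$ is large in terms of $n_0$, they decay superexponentially and the corrections have total norm at most $\eps^2$. We obtain a solution $U$, continuous in $t$, with $\|U-U^0\|_{\eps^3/2}\le C\eps^2$.

\textbf{Choice of $\kappa$.} The left-hand side of \eqref{eq:stress} is a linear map $\R^4\to\R^2$ that commutes with the dihedral group. The space $\R^4$ is the sum of the physical plane and of an inequivalent plane, on which $\zeta$ acts as a rotation by $5\pi/6$. By Schur's lemma the map vanishes on the second plane and is a scalar on the first. Its trace there is $\sum_m|\hat U(m)|^2\,m\cdot(A\nabla_kA)(\kappa m)$. At $t=\pm1$ the roots contribute a term with the sign of $t$ and of size at least $c\eps^3$, while the other frequencies contribute $O(\eps^4)$. So the trace vanishes for some $t\in(-1,1)$.
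\end{proof}

\section{Plane: Phase transitions}\label{sec:pt}

\subsection{Background}
Fix $U$ and $\kappa$ as in Theorem~\ref{th:exist}. Let $\M$ consist of $0$ and of the \emph{quasicrystals}
\[
V_{\theta,\alpha}(y):=U\bigl(\theta+\iota(\kappa e^{-i\alpha}y)\bigr),\qquad(\theta,\alpha)\in\T\times\R/2\pi\Z .
\]
All quasicrystals have the same energy, which is $H_*+O(\eps^2)$. Put $f_0:=\min_\M\F$. For $V\in\M$ the function $P_V:=\eps^{-2}AV$ solves $AP_V=-W'(V)$. As a function of $(\theta,\alpha)$, its value at the origin is bounded in $C^{26}$ uniformly in $\eps$.

The group $\Z/12$ acts freely on the parameters $(\theta,\alpha)$ without changing $V_{\theta,\alpha}$. We identify $\M$ with the flat quotient manifold together with an isolated point, placed at distance one from it. Let $\dist_y(V,V')$ be the distance between $V(y+\cdot)$ and $V'(y+\cdot)$. Finally, set
\[
R:=\eps^{-1/4},\qquad\Phi(w):=w^2+w^4 .
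\]

\begin{lemma}\label{lem:dist}
For small $\eps$, all $V,V'\in\M$ and $|y-x|\le10R$,
\[
\dist_y(V,V')^2\le C\fint_{B_{R/4}(x)}|V-V'|^2 .
\]
\end{lemma}
\begin{proof}
For $U=U^0$ and $\kappa=1$, restriction to $B_1$ embeds $\M$ in $L^2(B_1)$, since exponentials with distinct frequencies are linearly independent over the polynomials. Embeddings of compact manifolds are stable under small $C^1$ perturbations. Hence $\dist_y(V,V')\le C\|V-V'\|_{L^2(B_1(y))}$.

It remains to bound $\dist_y^2$ by its mean over $B_{R/8}(x)$. This is trivial if $V$ or $V'$ is zero. Otherwise choose parameters with $|\alpha-\alpha'|\le\pi/12$. Then $\dist_y$ is comparable to $|\alpha-\alpha'|$ plus the distances from $2\pi\Z$ of four affine functions $b+n\cdot(y-x)$, with $|b|\le\pi$. For each of these distances, both the mean square on $B_{R/8}(x)$ and the squared maximum on $B_{10R}(x)$ are comparable to $\min(1,b^2+R^2|n|^2)$.
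\end{proof}

\begin{definition}[Local distance]
For admissible $u$ let
\[
d(x)^2:=\min_{V\in\M}\fint_{B_{2R}(x)}\Phi(u-V),
\]
and let $d'(x)$ be the same quantity on $B_{R/2}(x)$. Choose a minimizer $V_x$ for $d(x)$ measurably, and put
\[
w_x:=u-V_x,\qquad P_x:=P_{V_x},\qquad g(x)^2:=\fint_{B_{2R}(x)}|Aw_x|^2 .
\]
\end{definition}

Fix a radial function $\chi$ with integral one that is the sixth power of a smooth function, is positive on $B_1$ and vanishes outside. Let $\chi_x(y):=R^{-2}\chi((y-x)/R)$. We write
\[
\B(V,w):=W(V+w)-W(V)-W'(V)w=\tfrac12W''(V)w^2+(V-\tfrac13)w^3+\tfrac14w^4 ,
\]
and define the \emph{local excess}
\[
\E(x):=\F(V_x)-f_0+\int\chi_x\B(V_x,w_x)+\eps^{-1}g(x)^2 .
\]

\subsection{Stability analysis on a large ball}
\begin{proposition}[Local stability]\label{prop:local}
As $\eps\to0$ we have $\E\ge-o(1)d^2$, uniformly in $u$, $x$ and $\mu\in\I$. For every $t>0$ there is $c_t>0$ such that, for small $\eps$, $\E\ge c_td^2$ wherever $d'\ge td$.
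\end{proposition}

We argue along sequences with $\eps\to0$, in the variable $X=(y-x)/R$. To avoid repeated extractions, all limits are taken along a fixed free ultrafilter.

A \emph{wave sequence} is a sequence of real functions $v$, bounded in $L^2(B_2)$, with $R\,A(-i\nabla/R)v\to0$ in $L^2(B_2)$. An \emph{orientation} is a sequence of angles $\alpha$. For $m\in M$ let $E^\alpha_m(X):=\exp\bigl(iR(e^{i\alpha}m)\cdot X\bigr)$, let $z_m^\alpha$ be the weak limit of $vE_{-m}^\alpha$, and put $v^\alpha:=\sum_{k\in\Sigma}z_k^\alpha E_k^\alpha$. Two orientations are \emph{distinct} if $R\dist(\alpha-\alpha',\frac\pi6\Z)\to\infty$. By Bessel's inequality, a maximal family of distinct orientations with $z^\alpha\ne0$ is countable. We fix one and index it by $j$.

\begin{lemma}[Moments of wave sequences]\label{lem:waves}
Let $v$ be a wave sequence.
\begin{enumerate}
\item[(a)] The integrals $\int\chi v^3$ are bounded. For any orientation, $z^\alpha_m=0$ if $m\notin\Sigma$. For $k\in\Sigma$, the function $z_k^\alpha$ is constant in the direction $\lim e^{i\alpha}k$, and $\int\chi\,(v^2-(v^\alpha)^2)E_k^\alpha\to0$.
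\item[(b)] Let $v$ be bounded in $L^4(B_2)$, and let $\bar p$ be the weak limit of $v^2$. Then $\sum_jp_j\le\bar p$ almost everywhere, and
\[
\lim\int\chi v^3=\int\chi\sum_jT_j,\qquad
\lim\int\chi v^4\ge\int\chi\sum_j\Bigl[K_j+\bigl(\tfrac12-\sigma_j\bigr)p_j(\bar p-p_j)\Bigr].
\]
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:B}. We also need a rigidity statement for the phases.

\begin{lemma}\label{lem:phase}
Let $\theta$ be a measurable map from $B_1$ to $\T$, or a square integrable map from $B_1$ to $\R^4$. Suppose that $k(\theta)$ is constant in the direction $k$ for every $k\in\Sigma$. Then $k(\theta(X))=k(\theta_0)+\beta\,k^\perp\cdot X$ for some constants $\theta_0$ and $\beta$.
\end{lemma}
\begin{proof}
Write $k(\theta(X))=\theta_k(k^\perp\cdot X)$. If $k+l+n=0$, then $\theta_k(s)+\theta_l(t)+\theta_n(-s-t)=0$ almost everywhere in an ellipse. Average this identity, or its exponential, in $t$ against a bump function. This expresses $\theta_k$, or $e^{i\theta_k}$, locally through a convolution of $L^2$ functions, so $\theta_k$ is continuous. Continuous solutions of this Pexider equation are affine with a common slope. Any two roots are linked by a chain of triangles, so all slopes agree.
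\end{proof}

Up to $o(1)$, the term $\beta\,k^\perp\cdot X$ is the effect of a rotation by $\beta/R$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take a sequence with $\eps\to0$, $d>0$ and $\lim\E/d^2\le0$. It suffices to show that $\E/d^2\to0$ and $d'/d\to0$. We drop the index $x$ and evaluate $H$ at the limiting value of $\mu$.

Since $\B\ge-Cw^2$, we have $g\le CR^{-2}d$. So $w/d$ is a wave sequence. If $V=V_{\theta,\alpha}$, then $V-a\sum_ke^{ik(\theta)}E_k^\alpha\to0$ uniformly on $B_2$.

\textbf{Case $d\to\infty$.} Both claims follow from $\B\ge c\Phi(w)-C$.

\textbf{Case $0<\lim d<\infty$.} Now $u$ is a wave sequence bounded in $L^4$. By Lemma~\ref{lem:waves}(a), and since $W'(U^0)$ has no frequencies in $\Sigma$, we have $\int\chi W'(V)w\to0$. Also $\int\chi W(V)-\F(V)\to0$. Hence
\[
\lim\E\ge\lim\int\chi W(u)-H_0\ge0
\]
by Lemma~\ref{lem:waves}(b) and Proposition~\ref{prop:several}. So equality holds in \eqref{eq:several} almost everywhere in $B_1$.

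In particular each $z^j(X)$ lies in $\mathcal Z\cup\{0\}$, so $|z_k^j|$ does not depend on $k$. Being constant in two directions, it is constant on $B_1$. Thus either $\bar p=0$ on $B_1$, or a single orientation has $z^j\in\mathcal Z$ and $p_j=\bar p$ on $B_1$. In the latter case $u-u^j\to0$ in $L^2(B_1)$, and Lemma~\ref{lem:phase} applies to the phases of $z^j$. In both cases there are $V'\in\M$ with $u-V'\to0$ in $L^2(B_1)$, hence in $L^3(B_1)$, and with $\int\chi W(V')\to H_0$. Consequently
\[
\tfrac14\int\chi(u-V')^4=\int\chi\bigl(W(u)-W(V')\bigr)+o(1)\to0,
\]
and $d'\to0$.

\textbf{Case $d\to0$.} Let $v:=w/d$. By Lemma~\ref{lem:waves}(a), $\int\chi w^3=O(d^3)$. If $V=0$, then $\int\chi\B\ge c\int\chi\Phi(w)-O(d^3)$, because $\mu<0$. This gives both claims.

Otherwise rotate so that $V$ has orientation $0$. Let $\dot z$ be the amplitude of $v$ in this orientation, and put $s:=v^0$ and $r:=v-s$. Approximate $\dot z$ in $L^2$ by bounded amplitudes, and let $\tilde s,\tilde r$ be the corresponding functions. Then $d\int\chi Vv^2\tilde s\to0$, and
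\[
dVv^2\tilde r\ge-\tfrac16d^2v^4-\tfrac32V^2\tilde r^2 .
\]
Removing the approximation, we find
\[
\lim d^{-2}\int\chi\B\ge\lim\int\chi\Bigl[\tfrac12W''(V)v^2-\tfrac32V^2r^2+\tfrac1{12}d^2v^4\Bigr].
\]
By Lemma~\ref{lem:waves}(a), $rE^0_m\rightharpoonup0$ for every $m\in M$. So the mixed terms in $s$ and $r$ vanish in the limit, and the same lemma gives $\int\chi Vr^2\to0$. Since $\frac12W''(V)-\frac32V^2=-\frac\mu2-V$, we conclude that
\[
\lim\frac\E{d^2}\ge\frac12\int\chi\,D^2H[\dot z,\dot z]+\lim\int\chi\Bigl[\frac{|\mu|}2r^2+\frac{d^2}{12}v^4\Bigr],
\]
where the Hessian is taken at the limiting amplitude of $V$.

All terms are nonnegative, so they vanish. Thus $\dot z(X)$ is tangent to $\mathcal Z$. By Lemma~\ref{lem:phase} it is generated by the phases $k(\theta_0)+\beta k^\perp\cdot X$. Let $V'$ arise from $V$ by shifting the phase by $d\theta_0$ and rotating by $d\beta/R$. Then $V'-V=ds+o(d)$ uniformly on $B_1$. Together with $\int\chi r^2\to0$ and $\int\chi w^4=o(d^2)$, this gives $\int\chi\Phi(u-V')=o(d^2)$. Hence $d'/d\to0$.
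\end{proof}

\subsection{Main result}
For admissible $u$ choose radii $\ell\to\infty$ that realize the lower limit in \eqref{eq:energy}. Let $\mathsf m(\cdot)$ be an ultralimit of the averages over these balls. It is a translation invariant mean on uniformly locally integrable functions. Integrals against compactly supported kernels can be interchanged with $\mathsf m$, since the boundary terms are $O(1/\ell)$.

\begin{theorem}[Global stability]\label{th:stability}
For small $\eps$, all $\mu\in\I$ and all admissible $u$,
\[
\F(u)\ge f_0+c\,\mathsf m(d^2).
\]
\end{theorem}

To sum the local estimates we must control the terms that are linear in $w_x$. Let $\Omega_0(f,h):=f\nabla h-h\nabla f$ and
\[
\Omega(f,h):=\Omega_0(f,\Delta h)+\Omega_0(\Delta f,h)+(1+q^2)\Omega_0(f,h),
\]
so that $\divr\Omega(f,h)=fAh-hAf$. For $V,V'\in\M$ define
\[
G_V:=\nabla\Delta^{-1}\bigl(e(V)-\F(V)\bigr),\qquad J_{V,V'}:=G_V-G_{V'}+\Omega(P_V,V'-V).
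\]
Here $\Delta^{-1}$ acts on functions on $\T$ with mean zero. By \eqref{eq:dioph} it costs two of the powers of $\|m\|$ in our norms, so these fields are bounded uniformly in $\eps$, with all the derivatives that we need.

\begin{lemma}\label{lem:stream}
There are functions $\Psi_{V,V'}(y)$ such that, with $\delta:=\dist_y(V,V')$ and $\delta':=\dist_y(V,V'')$,
\[
|J_{V,V'}-\nabla^\perp\Psi_{V,V'}|(y)\le C\delta^2,\qquad|\Psi_{V,V'}-\Psi_{V'',V'}+\Psi_{V'',V}|(y)\le C(\delta^2+\delta'^2).
\]
\end{lemma}
\begin{proof}
The derivative of $J_{V,V'}(0)$ in $V'$ at $V'=V$ is an $\R^2$-valued one-form
\[
\mathsf j=\sum_{i=1}^4\mathsf j_i\,d\theta_i+\mathsf j_0\,d\alpha
\]
on the parameter space. Translations of the plane act on this space, and $\nabla$ acts on forms as the corresponding Lie derivative. For two quasicrystals,
\[
\divr J_{V,V'}=-\tfrac12\eps^2(P_{V'}-P_V)^2-\B(V,V'-V)
\]
is of second order. Hence $\divr\mathsf j=0$. Since $\nabla d\alpha=0$ and $\nabla d\theta_i$ is a multiple of $d\alpha$, the fields $\mathsf j_1,\dots,\mathsf j_4$ are divergence free.

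We have $\mathsf j_i=-\partial_iG_V+\Omega(P_V,\partial_iV)$ and $\Omega(e^{-ik\cdot y},e^{ik\cdot y})=-i\nabla_kA(k)$. So the mean of $\mathsf j_i$ over $\T$ vanishes by \eqref{eq:stress}. Thus $\mathsf j_i=\nabla^\perp\beta_i$ for functions $\beta_i$ with mean zero. The remainder $\mathsf j-\nabla^\perp(\sum_i\beta_i\,d\theta_i)$ is a divergence free multiple of $d\alpha$. Its coefficient is odd in $\theta$, because $U$ is even and $G$ and $\Omega$ contain an odd number of derivatives. So the coefficient has mean zero as well, and equals $\nabla^\perp\beta_0$.

We have found a one-form $\beta$ with $\mathsf j=\nabla^\perp\beta$. By \eqref{eq:dioph} it is bounded in $C^3$, and after averaging over $\Z/12$ it descends to $\M$. Let $\Psi_{V,V'}(0)$ be $\beta_V$ applied to the difference of the parameters, cut off smoothly outside a fixed neighbourhood of the diagonal. Set it to zero if $V$ or $V'$ is zero, and define $\Psi_{V,V'}(y)$ by translation. Both expressions in the lemma vanish to second order on the diagonal, so Taylor's formula gives the bounds.
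\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stability}]
Put $D:=\mathsf m(d^2)$ and $I_x:=G_{V_x}+\Omega(P_x,w_x)$. For each $x$ we have the identity
\[
e(u)=\F(V_x)+\divr I_x+\frac1{2\eps^2}(Aw_x)^2+\B(V_x,w_x).
\]
We integrate it against $\chi_x$ and apply $\mathsf m$ in $x$. The left-hand side becomes $\F(u)$. Lemma~\ref{lem:dist} gives
\begin{equation}\label{eq:neighbours}
\dist_y(V_x,V_{x'})\le C\bigl(d(x)+d(x')\bigr)\qquad\text{if }|x-x'|\le3R,\ |x-y|\le3R .
\end{equation}

\textbf{The divergence term.} Since $\int\nabla\chi_x(y)\,dx=0$ and $\int\chi_{x'}(y)\,dx'=1$, this term is the mean in $y$ of
\[
-\iint\chi_{x'}\nabla\chi_x\cdot(I_x-I_{x'})\,dx\,dx',\qquad I_x-I_{x'}=J_{V_x,V_{x'}}+\Omega(P_x-P_{x'},w_{x'}).
\]
By interior elliptic estimates, the derivatives of $w_{x'}$ up to order four have mean square at most $C(d(x')^2+g(x')^2)$ on $B_R(x')$. By \eqref{eq:neighbours}, the term with $\Omega$ therefore contributes at most $CR^{-1}(D+\mathsf m(g^2))$.

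By Lemma~\ref{lem:stream} we may replace $J$ by $\nabla^\perp\Psi$ at a cost of $CR^{-1}D$. After an integration by parts in $y$, what remains is the mean of
\[
\iint\Psi_{V_x,V_{x'}}\,\nabla\chi_x\cdot\nabla^\perp\chi_{x'}\,dx\,dx' .
\]
Subtracting $\Psi_{V_y,V_{x'}}-\Psi_{V_y,V_x}$ from the first factor does not change this integral. So its mean is at most $CR^{-2}D$ in absolute value, again by Lemma~\ref{lem:stream}.

\textbf{The stiffness term.} We have $Aw_x=Aw_{x'}+\eps^2(P_{x'}-P_x)$. Squaring, averaging against $\chi_{x'}(y)\,dx'$ and using \eqref{eq:neighbours} gives
\[
\mathsf m(g^2)\le2\,\mathsf m\Bigl(\int\chi_x(Aw_x)^2\Bigr)+C\eps^4D .
\]
For small $\eps$ the two steps yield $\F(u)-f_0\ge\mathsf m(\E)-o(1)D$.

\textbf{Summation.} Cover $B_{2R}(x)$ by boundedly many balls $B_{R/2}(x+x_i)$, with $x_i$ in a grid of mesh $R/4$. Neighbouring balls share a ball of radius $R/4$. Lemma~\ref{lem:dist} therefore gives $d(x)^2\le C\sum_id'(x+x_i)^2$, and so $D\le C_1\mathsf m(d'^2)$. Also $d'^2\le16d^2$. With $t^2=1/(2C_1)$ we obtain
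\[
D\le\tfrac12D+16C_1\,\mathsf m\bigl(d^21_{\{d'\ge td\}}\bigr).
\]
Proposition~\ref{prop:local} now shows that $\mathsf m(\E)\ge\bigl(\frac{c_t}{32C_1}-o(1)\bigr)D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $\mu\in\I$, Theorem~\ref{th:stability} shows that $\inf\F=f_0$. Let $u$ be an almost periodic minimizer. Then $d^2$ is almost periodic, nonnegative and of mean zero, so it vanishes identically. Thus $u$ agrees with an element of $\M$ on every ball of radius $2R$. By analyticity $u\in\M$.

The function $f(\mu):=\inf\F$ is finite, concave and nonincreasing on $\R$. On $\I$ it equals $\min(0,H_*+O(\eps^2))$. Since $\partial_\mu H_*=-12a^2$, the number $\mu_c:=\max\{\mu:f(\mu)=0\}$ equals $\mu_*+O(\eps^2)$.

For $\mu<\mu_c$, the energy of an almost periodic $u$ is at least $\frac12(\mu_c-\mu)$ times the mean of $u^2$. This proves the first statement. For $\mu_c<\mu\le-9/100$ we have $f<0$, so the almost periodic minimizers are exactly the quasicrystals.

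As $\mu\downarrow\mu_c$, a subsequence of the pairs $(U,\kappa)$ converges in $C^4(\T)\times\R$. The limit gives a nonzero quasiperiodic function with zero energy at $\mu_c$. It must belong to $\M$, so at $\mu_c$ both $0$ and the quasicrystals are minimizers.

Finally, the frequencies of a quasicrystal generate a dense subgroup of the plane, so it has no nonzero period.
\end{proof}

\section{Examples}

\subsection{Fixed stiffness near onset}
Consider the density $\frac12(Au)^2-\frac\lambda2u^2-\frac\nu3u^3+\frac14u^4$ with $\nu\ne0$. Substituting $\nu u$ for $u$ and dividing by $\nu^4$ gives \eqref{eq:energy} with $\eps=|\nu|$ and $\mu=\lambda/\nu^2$. So for small $\nu$ the uniform state freezes into a dodecagonal quasicrystal at $\lambda=-\frac{128}{1269}\nu^2+O(\nu^4)$. The quasicrystal remains the ground state at least up to $\lambda=-\frac9{100}\nu^2$.

\subsection{Periodic boxes}
Let $\mu_c<\mu\le-9/100$, and let $u_\ell$ minimize $\F$ among $\ell\Z^2$-periodic functions. Cutting off $u_*$ near the boundary of a square gives a periodic competitor. By Theorems~\ref{th:main} and~\ref{th:stability}, for large $\ell$,
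\[
0<\F(u_\ell)-\F(u_*)\le C_\eps\ell^{-1},\qquad\fint_{[0,\ell]^2}d^2\le C_\eps\ell^{-1}.
\]
Thus periodic approximants approach the ground state energy, but none of them attains it.

\appendix

\section{Proof of the auxiliary lemma for Section~\ref{sec:bif}}\label{app:A}
\begin{proof}[Proof of Lemma~\ref{lem:newton}]
Write
\[
F:=F(U),\quad L:=\eps^{-2}A^2+W''(U),\quad Z:=\partial U,\quad Z^0:=\partial U^0,\quad Y:=\eps^{-2}AZ .
\]
The hypotheses bound $Y$ and its derivatives up to order $25$ uniformly in $\eps$. We have $AY+W''(U)Z=\partial F$ and $\langle FZ\rangle=0$. Let $\Pi$ be the projection onto the frequencies with $|m|\le\rho$, where $\rho$ is small and fixed below. We seek $w=\xi\cdot Z+\phi$, with $\xi=\Pi\xi$ taking values in $\R^4$. The norm of $L^2(\T)$ is denoted by $|\cdot|_2$.

\textbf{Step 1: the bilinear form.} Put $C_Z\xi:=A(\xi\cdot Z)-\xi\cdot AZ$, and define $C_Y$ likewise. Both involve only the derivatives $\nabla^j\xi$ with $1\le j\le4$. With $h:=C_Z\xi+A\phi$ we have
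\[
Lw-\xi\cdot\partial F=\eps^{-2}Ah+C_Y\xi+W''(U)\phi .
\]
Testing against $\tilde w=\tilde\xi\cdot Z+\tilde\phi$ gives
\begin{equation}\label{eq:test}
\eps^{-2}\langle h\tilde h\rangle+\langle W''(U)\phi\tilde\phi+\tilde\phi C_Y\xi+\phi C_Y\tilde\xi\rangle+\langle\tilde\xi\cdot(YC_Z\xi+ZC_Y\xi+\phi\,\partial F)\rangle .
\end{equation}
By the product rule,
\[
Y_iC_Z\xi+Z_iC_Y\xi=\divr(\dots)+\sum_jb_{ij}\cdot\nabla\xi_j ,
\]
where the dots contain only derivatives of $\xi$ of positive order. The coefficients $b_{ij}$ are odd, so they have mean zero. Taking the mean of this identity for arbitrary $\xi$ shows that $\divr b_{ij}=Z_i\partial_jF-Z_j\partial_iF$.

Decompose $b_{ij}=\nabla^\perp\beta_{ij}+\nabla\gamma_{ij}$. The term $\nabla^\perp\beta_{ij}\cdot\nabla\xi_j=-\divr(\beta_{ij}\nabla^\perp\xi_j)$ joins the divergence, while $\gamma_{ij}$ is linear in $F$. So the last mean in \eqref{eq:test} equals $\mathfrak b(\xi,\tilde\xi)+\langle\tilde\xi\cdot\mathsf e\rangle$, where
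\[
|\mathfrak b(\xi,\tilde\xi)|\le C|\nabla\xi|_2|\nabla\tilde\xi|_2,\qquad\mathsf e_i:=\phi\,\partial_iF+\sum_j\nabla\gamma_{ij}\cdot\nabla\xi_j ,
\]
and $C$ does not depend on $\rho\le1$. Define
\[
\mathfrak q:=\eps^{-2}\langle h\tilde h\rangle+\langle W''(U)\phi\tilde\phi+\tilde\phi C_Y\xi+\phi C_Y\tilde\xi\rangle+\mathfrak b(\xi,\tilde\xi)+\langle\Pi(Z^0\phi)\cdot\Pi(Z^0\tilde\phi)\rangle .
\]
This is a bounded form on the Hilbert space of pairs $(\xi,\phi)$, with $\xi$ taken modulo constants and with squared norm $|\nabla\xi|_2^2+|(1-\Delta)^2\phi|_2^2$.

\textbf{Step 2: coercivity.} First let $\kappa=1$. We claim that for small $\rho$ and a large $\Lambda=\Lambda(\rho)$,
\begin{equation}\label{eq:coercive}
\Lambda|A(\xi\cdot Z^0+\phi)|_2^2+\langle W''(U^0)\phi^2\rangle+|\Pi(Z^0\phi)|_2^2\ge c|\phi|_2^2+c\rho^{-2}|\nabla\xi|_2^2 ,
\end{equation}
with $c$ independent of $\rho$. Split $\phi=\phi_1+\phi_2+\phi_3$. Here $\phi_1$ has the frequencies within $\rho$ of $\Sigma$, and $\phi_2$ has the remaining frequencies within $\eta\ll\rho$ of $\Gamma$.

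Write $\phi_1=\sum_k\dot z_ke^{ik(\theta)}$ with $\dot z=\Pi\dot z$. Then $\langle W''(U^0)\phi_1^2\rangle=\langle D^2H[\dot z,\dot z]\rangle$, while $\Pi(Z^0\phi)$ controls the component of $\dot z$ in $\ker D^2H$. Together these terms give $c|\phi_1|_2^2$. By Lemma~\ref{lem:geom}(a), $\langle W''(U^0)\phi_1\phi_2\rangle=0$. By Lemma~\ref{lem:geom}(b), $\langle U^0\phi_2^2\rangle=0$ if $\eta$ is small, so $\langle W''(U^0)\phi_2^2\rangle\ge|\mu||\phi_2|_2^2$. All terms with $\phi_3$ are absorbed for large $\Lambda$, since $|A\phi_3|_2\ge c\eta|\phi_3|_2$.

For $|m|\le\rho$, the coefficient of $\xi\cdot Z^0+\phi$ at $k+m$ is $ia\,k(\hat\xi(m))+\hat\phi(k+m)$. We have $|A(k+m)|\ge c|m|$ for all $k\in\Sigma$ with the possible exception of one pair $\pm k$, and the other roots span $M\otimes\R$. Hence the first term of \eqref{eq:coercive} and $|\phi_1|_2^2$ together control $\sum_m\min(1,\Lambda|m|^2)|\hat\xi(m)|^2$. For $\Lambda\ge\rho^{-2}$ this proves \eqref{eq:coercive}.

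Now fix $\rho$ so small that \eqref{eq:coercive} absorbs the terms with $C_Y$ and $\mathfrak b$. Note that $|(1-\Delta)^2\phi|_2\le C(|h|_2+|\phi|_2+|\nabla\xi|_2)$. As $\eps\to0$, the operator $(\xi,\phi)\mapsto h$ converges in norm to the one in \eqref{eq:coercive}, and $W''(U)\to W''(U^0)$. So $\mathfrak q$ is coercive, uniformly for small $\eps$.

\textbf{Step 3: analytic bounds.} By the Lax--Milgram theorem there is a unique pair with
\[
\mathfrak q\bigl((\xi,\phi),(\tilde\xi,\tilde\phi)\bigr)=-\langle F\tilde w\rangle\qquad\text{for all }(\tilde\xi,\tilde\phi).
\]
The right-hand side is a functional of norm at most $C\|F\|_r$, by $\langle FZ\rangle=0$ and \eqref{eq:dioph}.

Translate all coefficients and data by $\vartheta\in\mathbb C^4$, where $\operatorname{Im}\vartheta$ has dual norm less than $r$. The imaginary part changes the form by $O(\eps^{-2}r)=O(\eps)$, so the problem remains uniformly solvable. Its solution is holomorphic in $\vartheta$, and for real $\vartheta$ it is the translate of $(\xi,\phi)$. Its Fourier coefficients are therefore those of $(\xi,\phi)$ multiplied by $e^{im(\vartheta)}$. Normalize $\langle\xi\rangle=0$. By \eqref{eq:dioph},
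\[
|\hat\xi(m)|+|\hat\phi(m)|\le C(1+\|m\|)e^{-r\|m\|}\|F\|_r .
\]
This gives the bound on $w$. It also gives $\|\mathsf e\|_{r-\delta}+\|\xi\cdot\partial F\|_{r-\delta}\le C\delta^{-n_0}\|F\|_r^2$ for an absolute $n_0$.

\textbf{Step 4: the error.} Put $\lambda:=\Pi(Z^0\phi)$ and $E:=Lw+F-\xi\cdot\partial F$. Comparing $\mathfrak q$ with \eqref{eq:test} yields
\[
E=-\lambda\cdot Z^0,\qquad\Pi(ZE)=\Pi\mathsf e .
\]
On the range of $\Pi$, the map $\lambda\mapsto\Pi(Z(Z^0\cdot\lambda))$ differs from the invertible matrix $\langle Z^0\otimes Z^0\rangle$ by $O(\eps^2)$ in the operator norm of $\|\cdot\|_{r-\delta}$. Thus $\lambda$, and with it $Lw+F$, obeys the same bound as $\mathsf e$. Since $F(U+w)=F+Lw+(3U-1)w^2+w^3$, the second estimate follows after increasing $n_0$.

Finally we average $w$ over the dihedral group, which preserves the bounds on $w$ and on $Lw+F$. Every step is continuous in $(U,\kappa)$.
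\end{proof}

\section{Proof of the auxiliary lemma for Section~\ref{sec:pt}}\label{app:B}
\begin{proof}[Proof of Lemma~\ref{lem:waves}]
Let $\varphi\in C_c^\infty(B_2)$ be real. Test $R\,A(-i\nabla/R)v\to0$ against $\varphi E_{-m}^\alpha$. This gives $z_m^\alpha=0$ if $A(m)\ne0$, and the stated directional constancy if $m\in\Sigma$. The inequality $\sum_jp_j\le\bar p$ follows by expanding $\int\varphi^2(v-\sum_{j\le J}v^j)^2$.

Let $f:=\varphi v$ and
\[
\omega(\xi):=1+\dist(\xi,R\Gamma),\qquad\|f\|_*:=\|\omega\hat f\|_{L^2}.
\]
By interior elliptic estimates $R\,A(-i\nabla/R)f$ is bounded in $L^2$, so $\|f\|_*\le C$.

The \emph{windows} of an orientation $\alpha$ are the squares $Re^{i\alpha}k+[-L,L]^2$, $k\in\Sigma$. Let $f_j$ be the Fourier restriction of $f$ to the windows of orientation $j$. The translate of $\hat f$ to the centre of a window converges locally uniformly to $\widehat{\varphi z_k^j}$. So, up to an error that tends to zero in $L^2\cap L^\infty$, $f_j$ is $\varphi v^j$ with each $\varphi z^j_k$ replaced by its Fourier restriction to $[-L,L]^2$. As $L\to\infty$ these restrictions converge in $L^2$. In case (b) they also converge in $L^3$, by the theorem of M.~Riesz.

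\textbf{Step 1: the cubic term.} We claim that for every $\Lambda\ge1$ and large $R$,
\begin{equation}\label{eq:trilinear}
\Bigl|\int h_1h_2h_3\Bigr|\le C\Lambda^{-1/2}\prod_i\|h_i\|_*+C_\Lambda\|\hat h_1\|_{L^\infty}\|h_2\|_{L^2}\|h_3\|_{L^2}.
\end{equation}
Write the integral over $\xi_1+\xi_2+\xi_3=0$, and split it dyadically according to $\omega(\xi_i)\sim\Lambda_i$. Suppose that $\Lambda_1\ge\Lambda_2\ge\Lambda_3$. For fixed $\xi_1$, the admissible $\xi_3$ have measure at most $C\Lambda_1\Lambda_3$. This follows from the transversality in Lemma~\ref{lem:geom}(b) if $\Lambda_1\le cR$, and from the area of $\{\omega\sim\Lambda_3\}$ otherwise. By Cauchy--Schwarz the piece is at most $C(\Lambda_1\Lambda_3)^{-1/2}\Lambda_2^{-1}\prod_i\|h_i\|_*$. The pieces with a weight above $\Lambda$ add up to the first term. If all weights are at most $2\Lambda$, fixing one frequency confines each of the others to a set of measure $C_\Lambda$. Schur's test then gives the second term.

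Since $\hat f$ is bounded, \eqref{eq:trilinear} shows that $\int\chi v^3$ is bounded.

For (b) let $h:=f-\sum_{j\le J}f_j$. The functions $\hat f$ are uniformly Lipschitz and $\|f\|_*\le C$. So a sequence of frequencies at which $\hat f$ does not tend to zero stays at bounded distance from $R\Gamma$. By maximality of the family, it stays at bounded distance from the centre of a window of some orientation $j$. The limit of $\hat f$ along it is then a value of $\widehat{\varphi z_k^j}$. Bessel's inequality and the Riemann--Lebesgue lemma show that $\lim\|\hat h\|_{L^\infty}$ tends to zero as first $L\to\infty$ and then $J\to\infty$.

By \eqref{eq:trilinear} we may thus replace $\int f^3$ by $\int(\sum_{j\le J}f_j)^3$. By Lemma~\ref{lem:geom}(b) and transversality, three window centres have a bounded sum only if they form a triangle within one orientation. Hence $\int f^3\to\int\varphi^3\sum_jT_j$.

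\textbf{Step 2: the quadratic terms.} Fix $J$ distinct orientations, and rotate so that the $j$-th one is $0$. For $m\in S:=(\Sigma+\Sigma)\setminus\{0\}$, Plancherel's theorem gives
\[
\int\Bigl(2f^2-2f_j^2-\sum_{l\ne j}f_l^2\Bigr)E^0_{-m}=\int c_m(\xi)\,\hat f(\xi)\,\overline{\hat f(\xi-Rm)}\,d\xi .
\]
Here $c_m\in\{0,1,2\}$, and $c_m=0$ if both frequencies lie in windows of $j$. At a cost of $O(L^{-1/2})$ we keep only the pairs $(\xi,\xi-Rm)$ in which both weights are at most $\sqrt L$. Let $L$ be large, and let $R$ be large in terms of $L$.

If one frequency of such a pair lies in a window of $j$, then so does the other, by Lemma~\ref{lem:geom}(a). Such pairs do not contribute.

A frequency $\xi$ outside these windows belongs to such a pair for at most one $m$, and this $m$ is not a root. Indeed, otherwise a limit point $k$ of $\xi/R$ satisfies $k,k-m\in\Gamma$ for two values of $m$, or for a root $m$. By Lemma~\ref{lem:geom}, $k$ is a root. For one of these values $m\ne2k$, so the roots $k$ and $k-m$ are not parallel. Transversality gives $|\xi-Rk|\le C\sqrt L$, which puts $\xi$ in a window.

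For $m\in\Sigma$ the integral is therefore $O(L^{-1/2})$. Taking $J=1$ completes the proof of (a).

The sum of the absolute values of the integrals over $m\in S$ is at most $2\|f-f_j\|_{L^2}^2+O(L^{-1/2})$. In case (b), let $e_{j,m}$ be the weak limit of
\[
\Bigl(2v^2-2(v^j)^2-\sum_{l\ne j,\ l\le J}(v^l)^2\Bigr)E^j_{-m}.
\]
Let $L\to\infty$, and then concentrate $\varphi^2$ at a Lebesgue point. We obtain, almost everywhere,
\begin{equation}\label{eq:matching}
e_{j,m}=0\ \text{ for }m\in\Sigma,\qquad\sum_{m\in S}|e_{j,m}|\le2(\bar p-p_j).
\end{equation}

\textbf{Step 3: the quartic term.} Use $v^4\ge2\phi v^2-\phi^2$ with $\phi:=\bar p+\sum_{j\le J}\bigl((v^j)^2-p_j\bigr)$. Since $(v^j)^2-p_j=\sum_{m\in S}\psi_m(z^j)E_m^j$, we find
\[
\lim\int\chi v^4\ge\int\chi\Bigl[\bar p^2+\sum_{j\le J}\Bigl(K_j-p_j^2+\sum_{m\in S}\overline{\psi_m(z^j)}\,e_{j,m}\Bigr)\Bigr].
\]
By \eqref{eq:matching} and the last inequality in \eqref{eq:moments}, the innermost sum is at least $-(\frac12+\sigma_j)p_j(\bar p-p_j)$. Now use $\bar p^2\ge\sum_{j\le J}p_j\bar p$ and let $J\to\infty$.
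\end{proof}

\begin{thebibliography}{JTZS15}
\bibitem[AM78]{AM} S.~Alexander and J.~McTague. Should all crystals be bcc? Landau theory of solidification and crystal nucleation. \emph{Phys. Rev. Lett.} 41 (1978).
\bibitem[BIS17]{BIS} B.~Braaksma, G.~Iooss and L.~Stolovitch. Proof of quasipatterns for the Swift--Hohenberg equation. \emph{Comm. Math. Phys.} 353 (2017).
\bibitem[BJS91]{BJS} M.~Baake, D.~Joseph and M.~Schlottmann. The root lattice $D_4$ and planar quasilattices with octagonal and dodecagonal symmetry. \emph{Int. J. Mod. Phys. B} 5 (1991).
\bibitem[BL15]{BL} X.~Blanc and M.~Lewin. The crystallization conjecture: a review. \emph{EMS Surv. Math. Sci.} 2 (2015).
\bibitem[DR24]{DR} S.~Daneri and E.~Runa. A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions. arXiv:2406.13773.
\bibitem[G\'er98]{Ger} P.~G\'erard. Description du d\'efaut de compacit\'e de l'injection de Sobolev. \emph{ESAIM Control Optim. Calc. Var.} 3 (1998).
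\bibitem[IR10]{IR} G.~Iooss and A.~M.~Rucklidge. On the existence of quasipattern solutions of the Swift--Hohenberg equation. \emph{J. Nonlinear Sci.} 20 (2010).
\bibitem[JMR95]{JMR} J.-L.~Joly, G.~M\'etivier and J.~Rauch. Trilinear compensated compactness and nonlinear geometric optics. \emph{Ann. of Math.} 142 (1995).
\bibitem[JTZS15]{JTZS} K.~Jiang, J.~Tong, P.~Zhang and A.-C.~Shi. Stability of two-dimensional soft quasicrystals in systems with two length scales. \emph{Phys. Rev. E} 92 (2015).
\bibitem[LP97]{LP} R.~Lifshitz and D.~M.~Petrich. Theoretical model for Faraday waves with multiple-frequency forcing. \emph{Phys. Rev. Lett.} 79 (1997).
\bibitem[Mos88]{Mos} J.~Moser. A stability theorem for minimal foliations on a torus. \emph{Ergodic Theory Dynam. Systems} 8 (1988).
\bibitem[MS26]{MS} C.~B.~Muratov and T.~M.~Simon. Wigner crystallization in the plane, arXiv:2612.00414; Rigidity of the Abrikosov lattice, arXiv:2612.10083.
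\bibitem[MT85]{MT} N.~D.~Mermin and S.~M.~Troian. Mean-field theory of quasicrystalline order. \emph{Phys. Rev. Lett.} 54 (1985).
\bibitem[Rad87]{Rad} C.~Radin. Low temperature and the origin of crystalline symmetry. \emph{Int. J. Mod. Phys. B} 1 (1987).
\bibitem[Reg26]{Reg} D.~Reggiani. Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies. arXiv:2610.08485.
\bibitem[SBL18]{SBL} S.~Savitz, M.~Babadi and R.~Lifshitz. Multiple-scale structures: from Faraday waves to soft-matter quasicrystals. \emph{IUCrJ} 5 (2018). arXiv:1710.00832.
\bibitem[SS24]{SS} A.~Shalova and A.~Schlichting. Solutions of stationary McKean--Vlasov equation on a high-dimensional sphere and other Riemannian manifolds. arXiv preprint, December 2024.
\bibitem[SZ89]{SZ} D.~Salamon and E.~Zehnder. KAM theory in configuration space. \emph{Comment. Math. Helv.} 64 (1989).
\bibitem[The06]{Th} F.~Theil. A proof of crystallization in two dimensions. \emph{Comm. Math. Phys.} 262 (2006).
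\end{thebibliography}

\end{document}
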